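\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\1}{\mathbf{1}}
\newcommand{\wB}{\widetilde{B}}
\newcommand{\wr}{\widehat{\rho}}

\begin{document}

\title[A fourth order Talenti theorem]{A fourth order Talenti theorem: symmetrizing clamped plates and their loads}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Talenti's comparison theorem is extended from membranes to clamped plates, in every dimension. A nonnegative deflection of an arbitrary bounded plate, under an arbitrary load, is less concentrated than the deflection of the clamped ball under the rearranged load. In particular, symmetrization increases the maximal deflection and every $L^p$ norm. The theorem covers all tensions and all compressions below the buckling load of the ball, and it remains true when the ball of equal volume is replaced by the smaller ball of equal torsional rigidity.

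The proof replaces level sets by a family of obstacle problems. It also yields P\'olya--Szeg\H{o} principles of second and third order for nonnegative functions.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let a clamped plate occupy a bounded open set $\Om\subset\R^N$, $N\ge1$. Its deflection under a load $\rho$ satisfies
\begin{equation}\label{plate}
\begin{cases}
\Delta^2u+\gamma\Delta u=\rho&\text{in }\Om,\\
u=\frac{\partial u}{\partial n}=0&\text{on }\partial\Om,
\end{cases}
\end{equation}
where $\gamma>0$ represents lateral compression and $\gamma<0$ tension. How large can the deflection be, if one knows only the size of the plate and the distribution function of the load?

\subsection*{Second order analogues}
For membranes, Talenti \cite{Tal76} gave a complete answer. If $-\Delta u=\rho\ge0$ in $\Om$ and $-\Delta v=\rho^*$ in $\Om^*$, with zero boundary values, then $u^*\le v$. Here $\Om^*$ is the centered ball with the volume of $\Om$, and the star on a function denotes symmetric decreasing rearrangement. This one statement reduces the sharp estimation of every rearrangement invariant norm of $u$ to an ordinary differential equation. In particular it controls quantities, such as the maximum of $u$, that energy inequalities cannot reach.

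Talenti's proof tests the equation with the truncations $(u-c)_+$. These do not belong to $H^2$, and so the proof does not apply to \eqref{plate}. When $u\ge0$ and $\Om$ is smooth one can use the second order theorem twice, but that compares $u$ with a \emph{hinged} ball and loses the clamping. For a uniformly loaded disk, it overestimates the maximal deflection by a factor of $3$.

\subsection*{Fourth order results}
We obtain the sharp comparison, with a clamped ball.

\subsubsection*{Arbitrary load, tension or compression, all dimensions --- Theorem \ref{th:main}}
Every nonnegative solution or subsolution of \eqref{plate} is less concentrated than the solution on the ball with the rearranged load. The ball need only have the torsional rigidity of $\Om$. Consequences include sharp bounds for the maximal deflection and in terms of the total load (Corollary \ref{co:bounds}), and a comparison theorem for nonlinear plates (Corollary \ref{co:nonlinear}).

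\subsubsection*{Rearrangement in $H^2_0$ and $H^3_0$ --- Theorems \ref{th:second} and \ref{th:third}}
A nonnegative function in $H^2_0(\Om)$ can be made radial so that its bending energy decreases, its concentration increases, and its mass and Dirichlet integral are unchanged. A related construction works in $H^3_0(\Om)$. It extends Szeg\H{o}'s theorem on plates with a positive first eigenfunction to sixth order operators.

\smallskip
All these results assume $u\ge0$, and we have not been able to remove that assumption. It holds for every domain and every load if the plate rests on a rigid foundation. It holds also for every nonnegative load if the Green function of $\Om$ is positive. Section \ref{sec:open} lists what remains open.

\subsection*{Methods and related literature}
The sharp inequalities known for clamped plates of general shape come from energy comparisons. Szeg\H{o} \cite{Sz50} showed that the disk minimizes the fundamental tone and the buckling load among plates whose first eigenfunction has one sign. Freitas and Leylekian \cite{FL} treated tension. Rayleigh's conjecture was proved without sign condition for $N=2,3$ by Nadirashvili \cite{Nad} and Ashbaugh and Benguria \cite{AB}. Recent preprints of Suragan \cite{Sur} and Dai, Sun and Zhang \cite{DSZ1,DSZ2} cover the remaining dimensions and the buckling conjecture, the latter building on planar work of Tang and Zhang.

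For loaded plates, Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL} proved that the ball maximizes the compliance $\int\rho u$ when $\rho\equiv1$ and $\gamma=0$. Their questions about compression and variable loads prompted the present paper. The compliance under loads $|\rho|\le1$ has since been treated by Mortazavi \cite{Mor}, for all tensions and, when $N\le16$, for compressions. He also describes results of He for $\gamma=0$, and of Ibrahim on the compliance under rearranged loads. Bucur and Laugesen \cite{BL} have a Talenti type theorem for the Laplacian with mean zero data, which bounds $u$ in terms of $\Delta u$. Theorem \ref{th:main} differs from all of these by bounding the whole distribution of $u$ in terms of the load. We know of no earlier sharp result of that kind on general domains.

Our substitute for the truncation $(u-c)_+$ is the solution $u_c$ of the obstacle problem
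\[
u_c\ge0,\qquad \Delta u_c=(\Delta u+c)\1_{\{u_c>0\}} .
\]
The function $u_c$ leaves the obstacle with zero slope, and so it is clamped. Further, $-\partial u_c/\partial c$ is the torsion function of $\{u_c>0\}$. Thus $u$ is a superposition of torsion functions, and we replace each one by the torsion function of a ball. Talenti's differential inequality then reappears, in dimension $N+2$.

Several ingredients are classical. The family $u_c$ is the weak form of a Hele-Shaw flow \cite{Gus}. Rearrangement at fixed torsional rigidity is an idea of Kohler-Jobin \cite{KJ}. The function $S^2$ in Lemma \ref{le:iso} is Weinberger's $P$-function \cite{Wei}, and that lemma is related to Borell's Brunn--Minkowski inequality for torsion \cite{Bor}. The main new step is the bending energy inequality in Proposition \ref{pr:layers}(iii), which needs no regularity of the free boundaries.

\section{\bf Comparison and rearrangement results}

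Throughout, $\Om$ is a nonempty bounded open set, functions are extended by zero, and $\|\cdot\|$ is the $L^2$ norm. The torsion function $\psi_\Om\in H^1_0(\Om)$ solves $-\Delta\psi_\Om=1$, and the torsional rigidity is
\[
T(\Om)=\int\psi_\Om=\max_{\varphi\in H^1_0(\Om)}\Big(2\int\varphi-\|\nabla\varphi\|^2\Big).
\]
We fix a centered ball $B=B_R$ such that
\[
T(B)\ge T(\Om).
\]
By Saint-Venant's inequality one may take $B=\Om^*$. The buckling load $\Lambda_1(B)$ is the minimum of $\|\Delta\varphi\|^2/\|\nabla\varphi\|^2$ over $H^2_0(B)$.

For nonnegative functions, write $f\prec g$ and call $f$ \emph{less concentrated} than $g$ if
\[
\int_{B_r}f^*\le\int_{B_r}g^*\qquad\text{for all }r>0 .
\]
Each of the following conditions is equivalent to $f\prec g$; see \cite{ALT}.
\begin{itemize}
\item $\int(f-c)_+\le\int(g-c)_+$ for all $c\ge0$.
\item $\int\Phi(f)\le\int\Phi(g)$ for all convex nondecreasing $\Phi$ with $\Phi(0)=0$.
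\item $\int f\varphi\le\int g^*\varphi^*$ for all $\varphi\ge0$.
\end{itemize}
A function is \emph{symmetric decreasing} if it is nonnegative, radial and nonincreasing in the radius.

\subsection{The comparison theorem}
Let $\rho\in L^2(\Om)$. Call $u\in H^2_0(\Om)$ a \emph{nonnegative subsolution} of \eqref{plate} if $u\ge0$ and
\begin{equation}\label{sub}
\int\big(\Delta u\,\Delta w-\gamma\nabla u\cdot\nabla w\big)\le\int\rho w
\qquad\text{for all }w\in H^2_0(\Om)\text{ with }0\le w\le u .
\end{equation}
Nonnegative weak solutions qualify. So does the deflection of a \emph{plate on a rigid foundation}, meaning a minimizer of
\[
\frac12\|\Delta u\|^2-\frac\gamma2\|\nabla u\|^2-\int\rho u
\]
among nonnegative functions in $H^2_0(\Om)$, because $u-\varepsilon w$ is a competitor.

\begin{theorem}[Talenti's theorem for clamped plates]\label{th:main}
Let $N\ge1$ and $\gamma<\Lambda_1(B)$, and let $u$ be a nonnegative subsolution of \eqref{plate}. Take a symmetric decreasing $\wr\in L^2(\R^N)$ with $\rho_+\prec\wr$, for example $\wr=(\rho_+)^*$, and let $v\in H^2_0(B)$ solve
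\[
\Delta^2v+\gamma\Delta v=\wr\qquad\text{in }B .
\]
Then $v$ is symmetric decreasing and
\[
u\prec v .
\]
In particular $\|u\|_{L^p}\le\|v\|_{L^p}$ for $1\le p\le\infty$. Also $\|\nabla u\|\le\|\nabla v\|$, and if $\gamma\ge0$ then $\|\Delta u\|\le\|\Delta v\|$.

If $B=\Om^*$ and $0<\|u\|_{L^p}=\|v\|_{L^p}<\infty$ for some $p\in[1,\infty]$, then $\Om$ is a ball up to a set of measure zero.
\end{theorem}

The theorem is sharp for every $\wr$, since one can take $\Om=B$ and $u=v$.

\subsection{Sharp bounds and nonlinear loads}
The deflection of the clamped ball under a unit point load at its center, when $\gamma=0$, is
\[
\Gamma(x)=\frac1{4N\omega_N}\int_{|x|}^R(r^2-|x|^2)\,r^{1-N}\,dr,\qquad x\in B,
\]
where $\omega_N=|B_1|$.

\begin{corollary}[Maximal deflection and total load]\label{co:bounds}
If $u$ is a nonnegative subsolution of \eqref{plate} with $\gamma=0$, then
\[
\|u\|_{L^\infty}\le\int_B\Gamma\,(\rho_+)^*\qquad\text{and}\qquad u\prec\|\rho_+\|_{L^1}\,\Gamma .
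\]
If $\rho\le1$ then $u\prec(R^2-|x|^2)_+^2/\big(8N(N+2)\big)$.
\end{corollary}

For instance, when $N=2$ the second bound gives $\max u\le|\Om|\,\|\rho_+\|_{L^1}/(16\pi^2)$. When $N=4$ and $\|\rho_+\|_{L^1}=1$, it gives the sharp estimate of Brezis--Merle type
\[
\int_\Om(e^{\alpha u}-1)\le\int_B(e^{\alpha\Gamma}-1)<\infty,\qquad0<\alpha<32\pi^2 .
\]

The next result carries Bandle's comparison theorem for nonlinear membranes \cite{Ban} over to plates.

\begin{corollary}[Nonlinear loads]\label{co:nonlinear}
Let $\gamma\le0$, and let $f:[0,L]\to[0,\infty)$ be continuous, convex and nondecreasing. Suppose the equation $\Delta^2v+\gamma\Delta v=f(v)$ has a symmetric decreasing solution $v\in H^2_0(\Om^*)$ with $v\le L$. Then the plate $\Om$ on a rigid foundation has an equilibrium $u\prec v$ under the load $f(u)$. If nonnegative loads produce nonnegative solutions of \eqref{plate} on $\Om$, then $\Delta^2u+\gamma\Delta u=f(u)$.
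\end{corollary}

With $f(u)=\lambda/(1-u)^2$, the corollary says that an electrostatically actuated plate of any shape sustains every voltage sustained in this way by the ball of the same volume.

\subsection{Rearrangement of second and third order}

\begin{theorem}[Second order P\'olya--Szeg\H{o} principle]\label{th:second}
For each nonnegative $u\in H^2_0(\Om)$ there is a symmetric decreasing $u^\sharp\in H^2_0(B)$ with
\[
u\prec u^\sharp,\qquad\int u^\sharp=\int u,\qquad\|\nabla u^\sharp\|=\|\nabla u\|,\qquad\|\Delta u^\sharp\|\le\|\Delta u\| .
\]
\end{theorem}

\begin{theorem}[Third order P\'olya--Szeg\H{o} principle]\label{th:third}
For each nonnegative $u\in H^3_0(\Om)$ there is a symmetric decreasing $U\in H^3_0(B)$ with
\[
u\prec U,\qquad\|\nabla u\|\le\|\nabla U\|,\qquad\|\Delta u\|\le\|\Delta U\|,\qquad\|\nabla\Delta U\|\le\|\nabla\Delta u\| .
\]
\end{theorem}

Let $\lambda_{m,k}(\Om)$ be the first eigenvalue of $(-\Delta)^mu=\lambda(-\Delta)^ku$ in $H^m_0(\Om)$. Using $u^\sharp$ or $U$ as a trial function on $B$ gives the following.

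\begin{corollary}[Szeg\H{o}'s theorem at fixed torsional rigidity, up to sixth order]\label{co:eigen}
Let $m\in\{2,3\}$ and $0\le k<m$. If $\lambda_{m,k}(\Om)$ has a nonnegative eigenfunction, then $\lambda_{m,k}(\Om)\ge\lambda_{m,k}(B)$.
\end{corollary}

\section{\bf Torsion functions and two extra dimensions}\label{sec:torsion}

\subsection*{Balls}
For $s\ge0$, let $r(s)$ be the radius of the ball with torsional rigidity $s$, and let $\Psi_s$ be its torsion function. With $r=r(s)$, we have
\[
s=\frac{\omega_Nr^{N+2}}{N(N+2)},\qquad\Psi_s(x)=\frac{(r^2-|x|^2)_+}{2N},\qquad I(s):=\frac{ds}{dr}=\frac{\omega_Nr^{N+1}}N .
\]

Equip $\R^{N+2}=\R^N_x\times\R^2_y$ with the measure $d\mu=dx\,dy/(2\pi N)$. If $\varphi\ge0$ on $\R^N$, then the body of revolution $\{|y|^2<2N\varphi(x)\}$ has measure $\int\varphi$. For $\varphi=\Psi_s$ that body is the ball of radius $r(s)$. Hence this ball has $\mu$-measure $s$ and surface area $2\pi N\,I(s)$.

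Let $\wB\subset\R^{N+2}$ be the ball of radius $R$. We regard radial functions $F$ on $\wB$ as functions of $s\in(0,T(B))$, with a prime denoting $d/ds$. Taking norms with respect to $\mu$, one has
\[
\|F\|^2=\int F^2\,ds,\qquad\|\nabla F\|^2=\int I^2F'^2\,ds,\qquad\Delta F=(I^2F')' .
\]
Define the projection
\[
PF(x)=\frac1{2\pi N}\int_{\R^2}F(x,y)\,dy=\frac1N\int_{|x|}^RF\,r\,dr,\qquad x\in B.
\]
It sends the indicator function of the ball of measure $s$ to $\Psi_s$.

\begin{lemma}\label{le:P}
For $k=0,1,2$, the map $P$ is a bijection from the radial functions in $H^k_0(\wB)$ to the radial functions in $H^{k+1}_0(B)$, where $H^0_0=L^2$. In these three cases, respectively,
\[
\|\nabla PF\|=\|F\|,\qquad\|\Delta PF\|=\|\nabla F\|,\qquad\|\nabla\Delta PF\|=\|\Delta F\| .
\]
\end{lemma}

\begin{proof}
Since $\partial_rPF=-rF/N$, the map is a bijection between smooth compactly supported radial functions, and the first identity holds. For such functions $\Delta PF=P\Delta F$. This gives the third identity, and also
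\[
\|\Delta PF\|^2=-\int\nabla PF\cdot\nabla P\Delta F=-\int F\Delta F\,d\mu=\|\nabla F\|^2 .
\]
The lemma follows by density.
\end{proof}

If $\varphi\in L^2(\R^N)$ is symmetric decreasing, let $\overline\varphi(s)$ be the mean value of $\varphi(x)$ over the sphere of radius $r(s)$ in $\R^{N+2}$. Then $\overline\varphi\in L^2(\wB)$ is nonnegative and nonincreasing, and
\begin{equation}\label{adjoint}
\int\varphi\,PF\,dx=\int\overline\varphi\,F\,ds,\qquad\int\varphi\,\Psi_s\,dx=\int_0^s\overline\varphi .
\end{equation}

\subsection*{Arbitrary sets}
Let $E\subset\R^N$ be a nonempty bounded open set, and write $\psi=\psi_E$. The first lemma is a form of Payne's classical bounds on the torsion function; see \cite{Ban}.

\begin{lemma}\label{le:payne}
$\psi\prec\Psi_{T(E)}$.
\end{lemma}

\begin{proof}
Put $L(c)=\int(\psi-c)_+$, so that $-L'(c)=|\{\psi>c\}|$ a.e. The equation for $\psi$ gives $\|\nabla(\psi-c)_+\|^2=L(c)$. Use the rearrangement of $(\psi-c)_+$ as a trial function for the torsional rigidity of the ball of volume $-L'(c)$. This shows $L\le C_N(-L')^{1+2/N}$, with equality when $E$ is a ball. Thus, while it is positive, $L^{2/(N+2)}$ decreases at least at the constant rate that it does for a ball. Since $L(0)=T(E)$, we get $L(c)\le\int(\Psi_{T(E)}-c)_+$ for all $c\ge0$.
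\end{proof}

\begin{lemma}\label{le:iso}
The function $S=\big(|\nabla\psi|^2+\frac2N\psi\big)^{1/2}$ is subharmonic in $E$, and
\[
\int_ES\ge I(T(E)) .
\]
\end{lemma}

\begin{proof}
The function $S$ is smooth and positive in $E$. With $A=D^2\psi+\frac1N\operatorname{Id}$, one computes $\nabla S^2=2A\nabla\psi$ and $\Delta S^2=2|A|^2$. Hence
\[
S\Delta S=|A|^2-\frac{|A\nabla\psi|^2}{S^2}\ge0 .
\]

Suppose $E$ is smooth. By Hopf's lemma, the body $\{|y|<\sqrt{2N\psi(x)}\}$ is smooth too. It has $\mu$-measure $T(E)$ and surface area
\[
2\pi\int_E\sqrt{2N\psi}\,\sqrt{1+\big|\nabla\sqrt{2N\psi}\big|^2}=2\pi N\int_ES .
\]
So the claim is the isoperimetric inequality in $\R^{N+2}$. In general, exhaust $E$ by smooth open sets. Their torsion functions converge to $\psi$ in $H^1_0(E)$, and so the corresponding functions $S$ converge in $L^2(E)$.
\end{proof}

\section{\bf Proof of Theorem \ref{th:second} --- truncation by obstacle problems}\label{sec:obstacle}

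The following proposition attaches to $u$ a radial function $F$ on $\wB$, together with functions $u_c$ that behave like the truncations $(F-c)_+$.

\begin{proposition}\label{pr:layers}
Let $u\in H^2_0(\Om)$ be nonnegative. There are functions $u_c\in H^2_0(\Om)$, $c\ge0$, that decrease from $u_0=u$ to $0$ as $c\to\infty$, and a nonincreasing function $F\ge0$ in $L^2(0,\infty)$ that vanishes for $s\ge T(\Om)$, with the following properties. Write
\[
t(c)=|\{s>0:F(s)>c\}|,\qquad e(c)=\int\Delta u\,\Delta u_c .
\]
\begin{itemize}
\item[(i)] For $a,b\ge0$,
\[
\int u_a=\int(F-a)_+\,ds,\qquad\int\nabla u_a\cdot\nabla u_b=\int(F-a)_+(F-b)_+\,ds .
\]
\item[(ii)] For $0\le a<b$, one has $u_a-u_b\prec\int_a^b\Psi_{t(c)}\,dc$.
\item[(iii)] The function $e$ is nonnegative and nonincreasing, and for $0<s_1<s_2$,
\[
I(s_1)^2\big(F(s_1)-F(s_2)\big)^2\le(s_2-s_1)\big(e(F(s_2))-e(F(s_1))\big).
\]
\end{itemize}
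\end{proposition}

\begin{proof}
Fix an open ball $D\supset\overline\Om$. For nonnegative $u\in H^1_0(D)$ and $c\ge0$, let $u_c$ be the minimizer of
\begin{equation}\label{obstacle}
\frac12\|\nabla(\varphi-u)\|^2+c\int\varphi\qquad\text{over }\varphi\in H^1_0(D),\ \varphi\ge0 ,
\end{equation}
and put $M(c)=\int u_c$. Clearly $u_0=u$. The map $u\mapsto u_c$ is the proximal map of a convex functional, and so it is $1$-Lipschitz for the norm $\|\nabla\cdot\|$.

In Steps 1--3 we take $u\in C_c^\infty(D)$ nonnegative, and write
\[
g=-\Delta u,\qquad E_c=\{u_c>0\},\qquad\psi_c=\psi_{E_c},\qquad t(c)=T(E_c),
\]
with $\psi_c=0$ if $E_c$ is empty. Step 4 passes to the function of the proposition.

\subsubsection*{\sc Step 1 --- the layers are torsion functions}
Problem \eqref{obstacle} is the classical obstacle problem with zero obstacle and smooth source $g-c$. We use the following facts from \cite[Chapter 1]{Fri}. The solution is monotone in the source, it belongs to $C^{1,1}_{loc}(D)$ by Frehse's theorem, and it satisfies $-\Delta u_c\ge g-c$ with equality in the open set $E_c$.

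In particular, $0\le u_b\le u_a\le u$ when $a<b$. So $u_c\in C^{1,1}(\R^N)$ has compact support, and $u_c=0$ when $c\ge\max g$. Since $D^2u_c=0$ a.e.\ outside $E_c$,
\begin{equation}\label{EL}
-\Delta u_c=(g-c)\1_{E_c},\qquad g\le c\ \text{ a.e.\ outside }E_c .
\end{equation}

Given $0\le a<b$, put $h=b-a$, $w=u_a-u_b$ and $\Sigma=E_a\setminus E_b$. Then $w\ge0$ belongs to $H^1_0(E_a)$, and \eqref{EL} gives
\begin{equation}\label{lapw}
-\Delta w=h\1_{E_b}+(g-a)\1_\Sigma\le h .
\end{equation}
The maximum principle in $E_b$ and in $E_a$ yields
\[
h\psi_b\le w\le h\psi_a .
\]
Apply these bounds on the intervals of a fine partition of $[a,b]$, and use Lemma \ref{le:payne} and the monotonicity of $t$. We obtain
\begin{equation}\label{layers}
M(a)-M(b)=\int_a^bt(c)\,dc,\qquad\int\varphi\,(u_a-u_b)\le\int_a^b\!\!\int\varphi^*\,\Psi_{t(c)}\,dx\,dc
\end{equation}
for every nonnegative $\varphi\in L^2(\R^N)$.

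\subsubsection*{\sc Step 2 --- energy identities}
Multiplying \eqref{lapw} by $u_b$ gives $\int\nabla w\cdot\nabla u_b=hM(b)$. Multiplying it by $w$ gives $\|\nabla w\|^2\le h\int w\le h^2T(D)$. Hence $\|\nabla u_a\|^2-\|\nabla u_b\|^2=2hM(b)+O(h^2)$. Summing over partitions, we find
\begin{equation}\label{dirichlet}
\int\nabla(u_a-u_b)\cdot\nabla u_b=(b-a)M(b),\qquad\|\nabla u_a\|^2-\|\nabla u_b\|^2=2\int_a^bM .
\end{equation}

Next, $\Delta u_c$ has integral zero and vanishes a.e.\ outside $E_c$, while $\Delta u-\Delta u_c$ is constant in $E_c$. Therefore $e(c)=\|\Delta u_c\|^2$. Similarly $\int\Delta w\,\Delta u_b=0$, and so
\begin{equation}\label{bending}
e(a)-e(b)=\|\Delta w\|^2 .
\end{equation}
In particular $e$ is nonincreasing and $\|\Delta u_c\|\le\|\Delta u\|$.

\subsubsection*{\sc Step 3 --- the bending energy of a layer}
We claim that
\begin{equation}\label{key}
(b-a)^2I(t(b))^2\le\big(e(a)-e(b)\big)\big(t(a)-t(b)\big),\qquad0\le a<b .
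\end{equation}

Suppose $E_a$ is nonempty, and let $S\in L^2(E_a)$ be the function of Lemma \ref{le:iso} for this set. We first show
\begin{equation}\label{test}
\int_{E_a}S\,\Delta w\ge0 .
\end{equation}
Choose a smooth convex function $H$ with $H=0$ on $(-\infty,1]$ and $H'=1$ on $[2,\infty)$. The function $\varepsilon H(w/\varepsilon)$ is nonnegative, of class $C^{1,1}$, and compactly supported in $E_a$. Since $S$ is subharmonic,
\[
0\le\int S\,H'(w/\varepsilon)\,\Delta w+\frac1\varepsilon\int S\,H''(w/\varepsilon)\,|\nabla w|^2 .
\]
Taylor's formula and $w\ge0$ imply $|\nabla w|^2\le2\|D^2w\|_{L^\infty}\,w$. So the last term is at most $C\int_{\{0<w<2\varepsilon\}}S$, which tends to $0$ with $\varepsilon$. As $\Delta w=0$ a.e.\ on $\{w=0\}$, inequality \eqref{test} follows.

From \eqref{lapw}, \eqref{test} and \eqref{bending} we deduce
\begin{equation}\label{cs}
h\int_{E_b}S\le\int_\Sigma S\,\Delta w\le\big(e(a)-e(b)\big)^{1/2}\Big(\int_\Sigma S^2\Big)^{1/2}.
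\end{equation}
To estimate the last factor, put $\chi=\psi_a-\psi_b$. Then $\|\nabla\chi\|^2=t(a)-t(b)$, because $\int\nabla\psi_a\cdot\nabla\psi_b=\int\psi_b$. Almost everywhere on $\Sigma$ we have $\psi_a=\chi$ and $\nabla\psi_a=\nabla\chi$. Fix $p>2$ such that $H^1_0(D)\subset L^p(D)$. By the H\"older and Sobolev inequalities,
\[
\int_\Sigma S^2\le\|\nabla\chi\|^2+\frac2N\int_\Sigma\chi\le t(a)-t(b)+C|\Sigma|^{1-1/p}\big(t(a)-t(b)\big)^{1/2}.
\]

For almost every $a$, the three monotone functions $e(c)$, $t(c)$ and $|E_c|$ are differentiable at $c=a$. Fix such an $a$ and let $b\searrow a$. Then $|\Sigma|=O(h)$, so that the last term above is $O(h^{3/2-1/p})=o(h)$, and also $\int_{E_b}S\to\int_{E_a}S$. Dividing \eqref{cs} by $h$ and using Lemma \ref{le:iso}, we get
\[
I(t(a))\le|e'(a)|^{1/2}\,|t'(a)|^{1/2}.
\]
This inequality is trivial when $E_a$ is empty, and so it holds almost everywhere. Integrate it and apply Cauchy--Schwarz. Since $I(t(c))$, $e(c)$ and $t(c)$ are nonincreasing, the result is \eqref{key}.

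\subsubsection*{\sc Step 4 --- approximation}
Now let $u\in H^2_0(\Om)$ be nonnegative. Mollification gives nonnegative functions $u^j\in C_c^\infty(D)$ converging to $u$ in $H^2(\R^N)$. Denote their associated quantities by $u^j_c,M_j,t_j,e_j$.

By the Lipschitz property, $u^j_c\to u_c$ in $H^1_0(D)$, uniformly in $c$. Hence $0\le u_b\le u_a\le u$ for $a<b$, and $u_c\to0$ in $H^1_0(D)$ as $c\to\infty$. By Step 2, $u^j_c$ converges also weakly in $H^2(\R^N)$. Thus $e_j(c)\to e(c)$, so that $e$ is nonnegative and nonincreasing. Moreover $u_c\in H^2_0(\Om)$, by Lemma \ref{le:sandwich} in the Appendix.

The functions $M_j$ are convex, nonincreasing and uniformly Lipschitz, and they converge to $M$. Define $t$ to be minus the right derivative of $M$. By convexity, $t_j(c)\to t(c)$ at each point $c>0$ where $t$ is continuous. Therefore \eqref{layers} and \eqref{dirichlet} hold for $u$, and \eqref{key} holds whenever $a,b>0$ are continuity points of $t$.

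\subsubsection*{\sc Step 5 --- the function $F$}
Put $F(s)=|\{c>0:t(c)>s\}|$. Since $t$ is nonincreasing and right continuous, it is the distribution function of $F$. Consequently
\[
\int(F-c)_+\,ds=\int_c^\infty t=M(c),\qquad\int(F-c)_+^2\,ds=2\int_c^\infty M=\|\nabla u_c\|^2 .
\]
For $a<b$ one has $(F-a)_+(F-b)_+=(F-b)_+^2+(b-a)(F-b)_+$, and so (i) follows from \eqref{dirichlet}. Property (ii) is contained in \eqref{layers}.

By (i), the function $\varphi=(u_a-u_b)/(b-a)\in H^1_0(\Om)$ satisfies $\|\nabla\varphi\|^2\le\int\varphi$. Hence $\int\varphi\le T(\Om)$. Letting $b\searrow a$ shows $t\le T(\Om)$, and so $F(s)=0$ for $s\ge T(\Om)$.

Finally, let $a,b$ be continuity points of $t$ with $F(s_2)<a<b<F(s_1)$. Then $s_1\le t(b)\le t(a)\le s_2$, and \eqref{key} gives
\[
(b-a)^2I(s_1)^2\le(s_2-s_1)\big(e(F(s_2))-e(F(s_1))\big).
\]
Letting $a\searrow F(s_2)$ and $b\nearrow F(s_1)$ proves (iii).
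\end{proof}

\begin{proof}[Proof of Theorem \ref{th:second}]
The function $\eta(s)=e(F(s))$ is nondecreasing, with values in $[0,\|\Delta u\|^2]$. By (iii) and Cauchy--Schwarz, $F$ is locally absolutely continuous on $(0,\infty)$, and $I^2F'^2\le\eta'$ a.e. Thus
\[
\int I^2F'^2\,ds\le\|\Delta u\|^2 .
\]
Also $F\in L^2$ and $F(T(B))=0$. A point is removable for $H^1$ in $\R^{N+2}$, and so $F\in H^1_0(\wB)$. Define
\[
u^\sharp=PF=\int_0^\infty\Psi_{t(c)}\,dc .
\]
By Lemma \ref{le:P}, $u^\sharp\in H^2_0(B)$ and $\|\Delta u^\sharp\|=\|\nabla F\|\le\|\Delta u\|$. Property (i) with $a=b=0$ gives $\int u^\sharp=\int u$ and $\|\nabla u^\sharp\|=\|F\|=\|\nabla u\|$. Property (ii) with $a=0$ and $b\to\infty$ gives $u\prec u^\sharp$.
\end{proof}

The remaining proofs use (iii) in the following form.

\begin{lemma}\label{le:ode}
Suppose $q$ is continuous on $[0,T(B)]$ and
\[
e(a)-e(b)\le\int_a^bq(t(c))\,dc\qquad\text{whenever }0\le a<b .
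\]
Then $-I^2F'\le q_+$ a.e.\ on $(0,T(B))$.
\end{lemma}

\begin{proof}
If $F(s_2)<c<F(s_1)$ then $s_1\le t(c)\le s_2$. Hence (iii) implies
\[
I(s_1)^2\big(F(s_1)-F(s_2)\big)\le(s_2-s_1)\max_{[s_1,s_2]}q_+ .
\]
Let $s_2\searrow s_1$.
\end{proof}

\section{\bf Proof of Theorem \ref{th:main} --- comparison with the clamped ball}

Let $u_c$ and $F$ be given by Proposition \ref{pr:layers}. Write $\varrho$ for the spherical mean of $\wr$, as in \eqref{adjoint}, and put
\[
m(s)=\int\wr\,\Psi_s\,dx=\int_0^s\varrho,\qquad Z(s)=\int_0^sF .
\]

\subsubsection*{\sc Step 1 --- a differential inequality for the plate $\Om$}
Let $0\le a<b$. The function $w=u_a-u_b$ is admissible in \eqref{sub}, and $\int\Delta u\,\Delta w=e(a)-e(b)$. By (i),
\[
\int\nabla u\cdot\nabla w=\int F\,\big((F-a)_+-(F-b)_+\big)\,ds=\int_a^bZ(t(c))\,dc .
\]
By (ii) and the assumption $\rho_+\prec\wr$,
\[
\int\rho w\le\int_a^b\!\!\int(\rho_+)^*\,\Psi_{t(c)}\,dx\,dc\le\int_a^bm(t(c))\,dc .
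\]
So Lemma \ref{le:ode} applies with $q=\gamma Z+m$, and
\begin{equation}\label{odeF}
-I^2F'\le(\gamma Z+m)_+\quad\text{a.e.},\qquad F(T(B))=0 .
\end{equation}

\subsubsection*{\sc Step 2 --- the equation for the ball}
The solution $v$ is unique since $\gamma<\Lambda_1(B)$, and hence it is radial. By Lemma \ref{le:P},
\begin{equation}\label{poincare}
\|\nabla Y\|^2\ge\Lambda_1(B)\|Y\|^2\qquad\text{for radial }Y\in H^1_0(\wB).
\end{equation}
That lemma and \eqref{adjoint} show also that $v=PV$, where $V$ is the unique minimizer of
\[
\frac12\|\nabla Y\|^2-\frac\gamma2\|Y\|^2-\int\varrho\,Y\,ds
\]
among radial $Y\in H^1_0(\wB)$. Since $\varrho$ is symmetric decreasing, replacing $V$ by the rearrangement of $|V|$ does not increase this functional. Thus $V$ is symmetric decreasing, and so is $v$. With $W(s)=\int_0^sV$, the Euler--Lagrange equation integrates to
\begin{equation}\label{odeV}
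0\le-I^2V'=\gamma W+m,\qquad V(T(B))=0 .
\end{equation}

\subsubsection*{\sc Step 3 --- $Z$ is at most $W$}
First suppose $\gamma\ge0$, and put $Y=F-V$. By \eqref{odeF} and \eqref{odeV}, we have $-I^2Y'\le\gamma\int_0^sY_+$. Integrating from $s$ to $T(B)$ gives $Y\le Y_1$, where $Y_1\in H^1_0(\wB)$ is the radial solution of $-\Delta Y_1=\gamma Y_+$. By \eqref{poincare},
\[
\|Y_+\|\le\|Y_1\|\le\frac{\gamma}{\Lambda_1(B)}\|Y_+\| .
\]
Hence $Y_+=0$. That is, $F\le V$ and so $Z\le W$.

Now suppose $\gamma<0$, and put $y=Z-W$. Then $y(0)=0$ and $y'(T(B))=0$. Where $y>0$ we have $(\gamma Z+m)_+\le\gamma W+m$, and so $y''=F'-V'\ge0$ a.e. On a maximal interval where $y>0$, the function is therefore convex and vanishes at the left endpoint. Its derivative is then positive and nondecreasing there. So the interval extends to $T(B)$ and $y'(T(B))>0$, a contradiction. Thus again $Z\le W$.

\subsubsection*{\sc Step 4 --- the inequalities}
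By Step 3 and the layer cake formula, $\int\zeta F\,ds\le\int\zeta V\,ds$ for every nonnegative nonincreasing $\zeta$. Take $\zeta=\overline\varphi$ with $\varphi=\1_{B_r}$. Then \eqref{adjoint} gives $u^\sharp\prec v$, and so $u\prec v$ by Theorem \ref{th:second}.

Taking $\zeta=F$ gives $\|F\|\le\|V\|$, which says $\|\nabla u\|\le\|\nabla v\|$. If $\gamma\ge0$, then \eqref{sub} with $w=u$ yields
\[
\|\Delta u\|^2\le\gamma\|\nabla u\|^2+\int\rho_+u\le\gamma\|\nabla v\|^2+\int\wr\,v=\|\Delta v\|^2 .
\]

\subsubsection*{\sc Step 5 --- equality}
Let $B=\Om^*$ and $0<\|v\|_{L^p}<\infty$. Suppose $\Om$ is not a ball up to a null set. Then Saint-Venant's inequality is strict \cite{Kes}, and so the centered ball $B_0$ with $T(B_0)=T(\Om)$ is strictly smaller than $B$. Let $v_0=PV_0$ be the solution on $B_0$ with load $\wr$. By what has been proved, $u\prec v_0$.

The strong maximum principle gives $V>0$ in $\wB$. The difference $V-V_0$ solves $\Delta Y+\gamma Y=0$ in $\wB_0$ and is positive on the boundary. Testing with its negative part and using \eqref{poincare}, we find $V\ge V_0$. Hence $v-v_0=P(V-V_0)$ is bounded below on $B_0$ by a positive constant. It follows that $\|u\|_{L^p}\le\|v_0\|_{L^p}<\|v\|_{L^p}$. \qed

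\subsection*{Proof of Corollary \ref{co:bounds}}
When $\gamma=0$, equation \eqref{odeV} says $-\partial_rV=m/I$. Integrating by parts in the definition of $P$ gives
\[
v(x)=\frac1{2\omega_N}\int_{|x|}^R(r^2-|x|^2)\,m\,r^{-N-1}\,dr,\qquad m=\int\wr(z)\,\frac{(r^2-|z|^2)_+}{2N}\,dz .
\]
Take $\wr=(\rho_+)^*$. Fubini's theorem shows $v(0)=\int\Gamma\,\wr$, and the bound $m\le\|\rho_+\|_{L^1}r^2/(2N)$ shows $v\le\|\rho_+\|_{L^1}\Gamma$. If $\rho\le1$, take instead $\wr=\1_{B\cup\Om^*}$, for which $v=(R^2-|x|^2)^2/\big(8N(N+2)\big)$. \qed

\subsection*{Proof of Corollary \ref{co:nonlinear}}
The set $K=\{\varphi\in L^2(\Om):\varphi\ge0,\ \varphi\prec v\}$ is nonempty, closed and convex, and its elements are bounded by $L$. For $\varphi\in K$, let $\mathcal A\varphi$ be the deflection of $\Om$ on a rigid foundation under the load $f(\varphi)$. That deflection is unique since $\gamma\le0$, and it depends on the load in a Lipschitz manner from $L^2(\Om)$ to $H^2_0(\Om)$. So $\mathcal A:K\to L^2(\Om)$ is continuous and compact.

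For each $c\ge0$, the function $(f-c)_+$ is convex and nondecreasing. Since $\varphi\prec v$ and $|\Om|=|\Om^*|$, it follows that $f(\varphi)\1_\Om\prec f(v)\1_{\Om^*}$. Theorem \ref{th:main} now gives $\mathcal A\varphi\in K$, and Schauder's theorem provides a fixed point $u$. If the unconstrained solution with load $f(u)$ is nonnegative, then it is also the constrained minimizer, and so it equals $u$. \qed

\section{\bf Proof of Theorem \ref{th:third} --- sixth order energies}

Let $u_c$ and $F$ be given by Proposition \ref{pr:layers}. The function $g=-\Delta u$ belongs to $H^1_0(\Om)$ and has integral zero. Therefore
\[
\int\nabla g\cdot\nabla u_c=e(c),\qquad\int\nabla g\cdot\nabla\psi_\Om=0 .
\]
Consider finite sums
\[
\zeta=\alpha+\sum_i\beta_i(F-c_i)_+\in L^2(0,T(B)),\qquad\varphi=\alpha\psi_\Om+\sum_i\beta_iu_{c_i}\in H^1_0(\Om).
\]
Property (i) and the identity $\int\nabla\psi_\Om\cdot\nabla u_c=\int u_c$ give
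\[
\|\zeta\|^2-\|\nabla\varphi\|^2=\alpha^2\big(T(B)-T(\Om)\big)\ge0 .
\]
Hence $\zeta\mapsto\int\nabla g\cdot\nabla\varphi=\sum_i\beta_ie(c_i)$ is a well defined linear functional of norm at most $\|\nabla g\|$. By the Riesz representation theorem, there is $G\in L^2(0,T(B))$ such that
\[
\|G\|\le\|\nabla\Delta u\|,\qquad\int G\,ds=0,\qquad e(c)=\int G\,(F-c)_+\,ds\quad\text{for all }c\ge0 .
\]

Put $q(s)=\int_0^sG$. Then $e(a)-e(b)=\int_a^bq(t(c))\,dc$, and so $-I^2F'\le q_+$ by Lemma \ref{le:ode}. Thus
\[
F(s)\le V(s):=\int_s^{T(B)}\frac{q_+}{I^2} .
\]
Since $q(0)=0$, the function $V$ is the radial solution in $H^1_0(\wB)$ of $-\Delta V=G\1_{\{q>0\}}$. It belongs to $H^2(\wB)$, and its normal derivative vanishes because $q(T(B))=0$. Hence $V\in H^2_0(\wB)$.

Let $U=PV$. By Lemma \ref{le:P}, $U\in H^3_0(B)$ and
\[
\|\nabla\Delta U\|=\|\Delta V\|\le\|G\|\le\|\nabla\Delta u\| .
\]
From $0\le F\le V$ we get that $U$ is symmetric decreasing, $u\prec u^\sharp\le U$, and $\|\nabla u\|=\|F\|\le\|V\|=\|\nabla U\|$. Lastly,
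\[
\|\Delta u\|^2=e(0)=\int GF\,ds=-\int qF'\,ds\le\int\frac{q_+^2}{I^2}\,ds=\|\nabla V\|^2=\|\Delta U\|^2 .
\]
The integration by parts has no boundary term at $s=0$, because $|q(s)|F(s)\le\|G\|_{L^2(0,s)}\|F\|$. \qed

\section{\bf Remarks and open problems}\label{sec:open}

Nonnegativity is used to ensure that $u_0=u$ and $0\le u_c\le u$ in the obstacle problem. If $u$ changes sign, then $u_c$ need not vanish outside $\Om$, and so it need not be a test function for \eqref{plate}.

\subsection*{Open problem 1}
Let $u$ be a sign changing solution of \eqref{plate}, and take $B=\Om^*$ and $\wr=|\rho|^*$. In which dimensions is $|u|\prec v$? Some restriction should be expected, as Maz'ya's pointwise bounds for the bilaplacian in arbitrary domains are confined to $N\le7$; see \cite{BM}.

\subsection*{Open problem 2}
Extend Theorem \ref{th:main} to the sphere and hyperbolic space, where the compliance inequality of \cite{ABLL} is valid. The main missing ingredient is a counterpart of Lemma \ref{le:iso}.

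\subsection*{Open problem 3}
Extend Theorem \ref{th:third} to $H^m_0(\Om)$ for $m\ge4$. That would prove the polyharmonic Faber--Krahn conjecture \cite{BF} for all domains having a nonnegative first eigenfunction.

\appendix

\section{\bf Functions squeezed under a clamped function}

\begin{lemma}\label{le:sandwich}
If $u\in H^2_0(\Om)$, $w\in H^2(\R^N)$ and $0\le w\le u$, then $w\in H^2_0(\Om)$.
\end{lemma}

\begin{proof}
We use two facts from \cite[Theorems 6.2.1 and 9.1.3]{AH}. A function in $H^k(\R^N)$ has Lebesgue points outside a set of $H^k$-capacity zero. A function $f\in H^2(\R^N)$ belongs to $H^2_0(\Om)$ if and only if, on $\R^N\setminus\Om$, the Lebesgue values of $f$ vanish $H^2$-quasi everywhere and those of $\nabla f$ vanish $H^1$-quasi everywhere.

Let $A(x,r)$ be the mean value of $u$ over $B_r(x)$. For $H^2$-quasi every $x\notin\Om$ we have $A(x,r)\to0$ as $r\to0$, and so the Lebesgue value of $w$ at $x$ is zero.

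For $H^1$-quasi every $x\notin\Om$, the mean value of $|\nabla u|$ over $B_r(x)$ tends to zero as well. That mean value bounds $|\partial A/\partial r|$, and hence $A(x,r)=o(r)$. With a standard mollifier $\theta_r$ supported in $B_r$, we get
\[
|(\nabla w*\theta_r)(x)|=|(w*\nabla\theta_r)(x)|\le\frac Cr\,A(x,r)\to0 .
\]
Thus the Lebesgue values of $\nabla w$ vanish $H^1$-quasi everywhere outside $\Om$.
\end{proof}

\end{document}
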